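\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotics of prime number races via Gaussian approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A prime number race ranks $n$ reduced residue classes modulo $q$ by the number of primes up to $x$ in each class. Under the generalized Riemann and linear independence hypotheses, every ranking has a logarithmic density. Earlier work leaves two questions open: exactly how fast $n$ may grow before some ranking loses its fair share $1/n!$, and how the leading places are distributed once $n$ exceeds a small power of $q$. We answer both under the same hypotheses. A necessary and sufficient condition for fairness is found for every modulus. The threshold is $\log q/\log\log\log q$ for primes and drops to $\log q/\log\log q$ for powers of two. For any fixed number of leading places we obtain an explicit asymptotic formula, uniformly in $n\le\varphi(q)$. The proofs express a ranking through the supremum of a random sum over a class of linear forms, and use a Gaussian approximation with relative error in which $n$ enters only logarithmically.
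\end{abstract}

\section{Introduction}

The Shanks--R\'enyi race compares the prime counting functions $\pi(x;q,a)$ as $a$ varies in $G=(\mathbb Z/q\mathbb Z)^\times$. Write $\varphi=\varphi(q)$. Let $A\subset G$ have $n\ge2$ elements, and let $a_1,\dots,a_k\in A$ be distinct. We denote by $\delta_A(a_1,\dots,a_k)$ the logarithmic density of the set of $x\ge2$ for which
\[
\pi(x;q,a_1)>\dots>\pi(x;q,a_k)>\pi(x;q,a)\quad\text{for all other }a\in A.
\]
The subscript is dropped when $k=n$. In a fair race this density would be $(n-k)!/n!$.

As in the earlier work on these densities, \emph{we assume GRH and LI throughout}. GRH is the Riemann hypothesis for Dirichlet $L$-functions. LI says that the multiset of nonnegative ordinates of the nontrivial zeros of the nonprincipal $L$-functions modulo $q$ is linearly independent over $\mathbb Q$. Put
\[
E(x;q,a)=x^{-1/2}(\log x)\bigl(\varphi\,\pi(x;q,a)-\pi(x)\bigr).
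\]
Rubinstein and Sarnak (1994) showed that $(E(x;q,a))_{a\in G}$ has a limiting logarithmic distribution, namely the law of
\begin{equation}\label{model}
X_a=-c_q(a)+\sum_{\chi\ne\chi_0}\sum_{\gamma_\chi>0}\frac{2\Rea(\chi(a)U_{\gamma_\chi})}{(1/4+\gamma_\chi^2)^{1/2}} .
\end{equation}
Here $1/2+i\gamma_\chi$ runs over the zeros of $L(s,\chi)$, the $U_{\gamma_\chi}$ are independent and uniform on the unit circle, and $c_q(a)+1$ is the number of square roots of $a$ in $G$. The density $\delta_A$ exists and equals the probability that the $X_a$ are in the corresponding order. They also proved that, for fixed $n$,
\begin{equation}\label{fair}
\max_{a_1,\dots,a_n}|n!\,\delta(a_1,\dots,a_n)-1|\to0\qquad(q\to\infty).
\end{equation}

Feuerverger and Martin (2000) asked how fast $n$ may grow in \eqref{fair}. Lamzouri (2012) allowed $n=o((\log q)^{1/2})$, and Harper and Lamzouri (2018) allowed $n=o(\log q/(\log\log q)^4)$. Ford, Harper and Lamzouri (2019) showed that \eqref{fair} fails when $n/\log q\to\infty$. These results place the transition at $(\log q)^{1+o(1)}$ but do not determine its order. Regarding the leading places, Harper and Lamzouri (2018) proved that $\delta_A(a_1)\sim1/n$ for $n=o(\varphi^{1/32})$. They also showed that the first two places can be biased when $n$ is a small power of $q$. We know of no later result that closes the gap in \eqref{fair}, or that gives an asymptotic formula for the leading places in larger races.

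We settle both problems. Define
\begin{equation}\label{kappa}
\kappa_q(n)=\max_{d\mid q}\ \min(1,n/d)\log d,\qquad
\eps_q(n)=\frac{\kappa_q(n)+\log\log 3n}{\log q}.
\end{equation}
Then \eqref{fair} holds if and only if $n\eps_q(n)\to0$. Biases therefore appear before $n$ reaches order $\log q$, at a point that depends on the divisors of $q$. For the leading places we find an asymptotic formula valid for every $A\subset G$. It shows that the leader is always asymptotically uniform. It also shows that, in the race among all classes modulo a large prime, ``$a$ first and $-a$ second'' receives one quarter of its fair share.

The method is adapted from the analysis of higher criticism by Qiu (2025). That paper writes a statistic as the supremum of a normalized empirical process, applies a Gaussian approximation of the type due to Chernozhukov, Chetverikov and Kato (2014), and shows that dependence fades at high thresholds. A ranking is also an event about a supremum, since it says that each member of a class of differences $X_a-X_{a'}$ is negative. Two changes are needed. The events are rare, so the approximation must have a relative error. The dependence also does not fade completely: correlations of order $1/\log q$ meet squared thresholds of order $\log n$, and this produces the explicit biases.

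Section~\ref{sec:GA} states the approximation theorems and Section~\ref{sec:races} states the results on races. The latter are proved in Sections~\ref{pf:lead}--\ref{pf:threshold}, the approximation theorems in Sections~\ref{pf:GA}--\ref{pf:GArace}, and two arithmetic lemmas in Section~\ref{pf:lemmas}. The appendix compares several families of moduli.

\section{Gaussian approximation theorems}\label{sec:GA}

Implied constants and the constants $c,C>0$ are absolute unless stated otherwise, and $q$ is sufficiently large. The letter $p$ denotes a prime, $\Lambda$ is von Mangoldt's function, and $\Phi$ is the standard normal distribution function. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

Let $v_1,v_2,\ldots\in\mathbb C^n$ satisfy $\sum_l\|v_l\|_\infty^2<\infty$. Let the $U_l$ be independent and uniform on the unit circle, and let the $g_l$ be independent circular complex Gaussian variables with $\EE|g_l|^2=1$. Set
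\[
S=\sum_l\Rea(v_lU_l),\qquad S^*=\sum_l\Rea(v_lg_l).
\]
Let $\mathcal F$ be a finite class of linear forms on $\mathbb R^n$ whose coefficient vectors have $\ell^1$ norm at most $2$, and let $h(x)=\max_{f\in\mathcal F}f(x)$.

\begin{theorem}\label{thm:GA}
Let $\beta,s>0$ with $\beta\sup_l\|v_l\|_\infty\le1$, and put $\eta=|\mathcal F|e^{-\beta s/2}$. For every $t\in\mathbb R$,
\[
\PP(h(S)\le t)\le(1+\eta)\exp\Bigl(C\beta^4\sum_l\|v_l\|_\infty^4\Bigr)\bigl(\PP(h(S^*)\le t+s)+\eta\bigr).
\]
The same holds with $S$ and $S^*$ interchanged.
\end{theorem}

\begin{remark}
The smoothing of the maximum follows Chatterjee (2005) and Chernozhukov, Chetverikov and Kato (2014). Lindeberg arguments for rare events appear in Sen and Vir\'ag (2013) and, for races with $n$ up to a small power of $q$, in Ford, Harper and Lamzouri (2019). In the present form the dimension enters only through $\eta$, which lets us take $n=\varphi$.
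\end{remark}

We next describe the Gaussian counterpart of \eqref{model}. For $\chi\ne\chi_0$, let $V(\chi)=\sum_{\gamma_\chi}(1/4+\gamma_\chi^2)^{-1}$, summed over ordinates of both signs. Let $L$ be the average of these $\varphi-1$ numbers, and put $V(\chi_0)=L$. Let $Z=(Z_a)_{a\in G}$ be centered Gaussian with the correlation matrix
\begin{equation}\label{R}
R(a,a')=\frac1{\varphi L}\sum_{\chi}V(\chi)\chi(a/a').
\end{equation}

The entries of $R$ are governed by a nonnegative function $W$ on $G$. For $d\mid q$, let $\mu_d$ be the uniform probability on the subgroup
\[
K_d=\{r\in G:r\equiv1\bmod q/d\}.
\]
For a prime power $m=p^e$, let $p^\alpha\,\|\,q$ with $\alpha\ge0$, and let $\nu_m$ be the uniform probability on $\{r\in G:r\equiv m\bmod q/p^\alpha\}$. If $p\nmid q$, this is the point mass at $m$. Define $W=W_1+W_2+W_3$ by
\begin{gather*}
W_1(r)=\sum_{d\mid q}\Lambda(d)\mu_d(r),\qquad W_2(r)=1_{\{r=-1\}}\log2,\\
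W_3(r)=\sum_{m\le q^3}\frac{\Lambda(m)}m\bigl(\nu_m(r)+\nu_m(r^{-1})\bigr).
\end{gather*}
The following lemma restates calculations of Fiorilli and Martin (2013) and Lamzouri (2013). We prove it in this form in Section~\ref{pf:lemmas}.

\begin{lemma}\label{lem:cov}
We have $V(\chi)\gg1$, $L=\log q+O(\log\log q)$, $\sum_rW(r)\ll\log q$, $W_3(1)\ll1$, and $W(r)\ll1$ for $r\ne1$. For $a\ne a'$,
\begin{equation}\label{RW}
R(a,a')=-W(a/a')/L+O(1/\varphi).
\end{equation}
Thus $R$ has off-diagonal entries $O(1/\log q)$, absolute row sums $O(1)$, and least eigenvalue $\gg1/\log q$. If $q$ is prime and $r_1,r_2$ are the least positive residues of $r\ne1$ and $r^{-1}$, then
\begin{equation}\label{Wprime}
W(r)=1_{\{r=-1\}}\log2+\frac{\Lambda(r_1)}{r_1}+\frac{\Lambda(r_2)}{r_2}+O\Bigl(\frac{\log^2q}{q}\Bigr).
\end{equation}
\end{lemma}

Let $P_A(a_1,\dots,a_k)$ be the probability that $Z_{a_1}>\dots>Z_{a_k}>Z_a$ for all other $a\in A$.

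\begin{theorem}\label{thm:GArace}
Uniformly over $A\subset G$, $k\le q^{1/100}$ and distinct $a_1,\dots,a_k\in A$,
\[
\delta_A(a_1,\dots,a_k)=\bigl(1+O(q^{-1/20})\bigr)P_A(a_1,\dots,a_k)+O\bigl(\exp(-q^{1/30})\bigr).
\]
\end{theorem}

\subsection{Proof sketch of Theorem~\ref{thm:GArace}}

After normalization, each term of \eqref{model} is $O(q^{-1/2})$ in every coordinate. Theorem~\ref{thm:GA} therefore applies with $\beta$ and $1/s$ small powers of $q$. It compares the race with a Gaussian race in which the required gaps are changed by $O(s)$. That change can be undone by translating only the $k$ leading coordinates, so its cost does not depend on $n$. The details are in Section~\ref{pf:GArace}.

\section{Race asymptotics}\label{sec:races}

We start with the leading places. Define $u_n$ by $n(1-\Phi(u_n))=1$.

\begin{theorem}\label{thm:lead}
Fix $k\ge1$. As $q\to\infty$, uniformly over $A\subset G$ with $n=|A|\ge2$ and distinct $a_1,\dots,a_k\in A$,
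\begin{equation}\label{lead}
\delta_A(a_1,\dots,a_k)\sim\frac{(n-k)!}{n!}\exp\Bigl(-\frac{2\log n}{\log q}\sum_{1\le i<j\le k}W(a_i/a_j)\Bigr).
\end{equation}
Moreover, for fixed $t\in\mathbb R$ and $n\to\infty$, the logarithmic density of the $x$ with
\[
\max_{a\in A}E(x;q,a)\le(\varphi L)^{1/2}(u_n+t/u_n)
\]
tends to $\exp(-e^{-t})$.
\end{theorem}

In particular, $\delta_A(a_1)\sim1/n$ throughout $2\le n\le\varphi$. The centered model is symmetric in the contestants when $A=G$, but not for general $A$. For $k=1$ and small $n$, Harper and Lamzouri (2018) also give an explicit error term, which we do not pursue.

\subsection{Complete rankings}

Let $z=(z_1,\dots,z_n)$, where $z_i$ is the expected $i$th largest of $n$ independent standard normal variables.

\begin{theorem}\label{thm:order}
There is an absolute constant $c_0\in(0,1/100]$ such that, for $2\le n\le q^{c_0}$ and distinct $a_1,\dots,a_n\in G$,
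\[
\log\bigl(n!\,\delta(a_1,\dots,a_n)\bigr)=-\frac1L\sum_{i<j}W(a_i/a_j)z_iz_j+O(\eps n^{3/4}+\eps^2n),
\]
where $\eps=\eps_q(n)$. The main term is $O(\eps n)$.
\end{theorem}

\subsection{The threshold for fairness}

Let $\Delta^\pm(q,n)$ be the maximum of $\pm\log(n!\,\delta(a_1,\dots,a_n))$ over all $n$-tuples of distinct classes. Both numbers are nonnegative, since $n!\,\delta$ averages to $1$ over the rankings of any set.

\begin{theorem}\label{thm:threshold}
(i) There are absolute constants $n_0,c_1>0$ such that, for $n_0\le n\le q^{c_1}$,
\[
\Delta^+(q,n)\ll n\eps_q(n),\qquad \Delta^-(q,n)\asymp n\eps_q(n).
\]
(ii) If $q$ is prime, $n\to\infty$ and $n\le\exp((\log q)^{1/3})$, then
\[
\Delta^+(q,n)\sim\Delta^-(q,n)\sim\frac{n\log\log n}{\log q}.
\]
(iii) Along any sequence with $q\to\infty$ and $2\le n\le\varphi(q)$, the limit \eqref{fair} holds if and only if $n\eps_q(n)\to0$.
\end{theorem}

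Part (ii) describes the transition itself. If $q$ is prime and $n\sim\theta\log q/\log\log\log q$ with $\theta>0$, then the largest and smallest values of $n!\,\delta$ tend to $e^{\theta}$ and $e^{-\theta}$. For composite $q$ we do not determine the order of $\Delta^+$, and part (iii) does not need it.

\section{Proof of Theorem~\ref{thm:lead}}\label{pf:lead}

Constants in this section may depend on $k$. We use two published inequalities. Part (i) below is the normal comparison lemma (Leadbetter, Lindgren and Rootz\'en, 1983, Section 4.2). Part (ii) is Theorem 1 of Chen, Dafnis and Paouris (2015), applied to indicator functions.

\begin{lemma}\label{lem:compare}
Let $\xi$ be a centered Gaussian vector with unit variances and correlations $r_{ij}$. Let $Q=\PP(\xi_j\le t_j\text{ for all }j)$.

(i) If $|r_{ij}|\le1/2$ for $i\ne j$, then
\[
\Bigl|Q-\prod_j\Phi(t_j)\Bigr|\ll\sum_{i<j}|r_{ij}|\exp\Bigl(-\frac{t_i^2+t_j^2}{2(1+|r_{ij}|)}\Bigr).
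\]
(ii) If $\|(r_{ij})\|\le\lambda$, then $Q\le\prod_j\Phi(t_j)^{1/\lambda}$.
\end{lemma}

\subsubsection*{Step 1: Reduction to the Gaussian race}

By Theorem~\ref{thm:GArace}, it is enough to prove \eqref{lead} for $P_A$. Passing to subsequences, we may assume that $n$ is constant or that $n\to\infty$. In the first case the restriction of $R$ to $A$ tends to the identity, and \eqref{lead} follows.

Suppose that $n\to\infty$. Label $A$ by $1,\dots,n$ with $a_1,\dots,a_k$ first, and write $r_{ij}$ for the correlations. By Lemma~\ref{lem:cov},
\[
\max_{i\ne j}|r_{ij}|\ll1/\log n,\qquad\max_i\sum_j|r_{ij}|\ll1.
\]
Put $u=u_n$, so that $u^2\sim2\log n$ and $n\Phi'(u)\sim u$. The quantity $B=u^2\sum_{i<j\le k}r_{ij}$ is bounded, and we may assume that it converges. By \eqref{RW}, it differs from the exponent in \eqref{lead} by $o(1)$. We must show that $n^kP_A\sim e^B$.

\subsubsection*{Step 2: Conditioning on the leaders}

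The event $\max_{i\le k}|Z_i|>(k+1)u$ has probability $o(n^{-k})$. We therefore condition on $Z_i=y_i=u+x_i/u$ for $i\le k$, with $\max_i|y_i|\le(k+1)u$. On this region the density of $(Z_1,\dots,Z_k)$ is
\[
\prod_{i\le k}\Phi'(y_i)\cdot\exp\Bigl(\sum_{i<j\le k}r_{ij}y_iy_j+O(1/\log n)\Bigr).
\]
Let $H_n(x)$ be $(n/u)^k$ times this density, and let it vanish off the region. Then $H_n(x)\ll e^{-\sum x_i}$ uniformly, and $H_n(x)\sim e^{B-\sum x_i}$ for fixed $x$. Also
\begin{equation}\label{integral}
n^kP_A=\int_{x_1>\dots>x_k}H_n(x)Q_n(x)\,dx+o(1),
\end{equation}
where $Q_n(x)$ is the conditional probability that $Z_j\le y_k$ for all $j>k$.

For $j>k$, put $s_j=\sum_{i\le k}|r_{ij}|$. Then $s_j\ll1/\log n$ and $\sum_js_j\ll1$. The conditional means are $O(s_ju)$, and the conditional covariances are $r_{jl}+O(s_js_l)$. Hence the conditional correlation matrix still has off-diagonal entries $O(1/\log n)$ and absolute row sums $O(1)$. After standardization, the threshold for $Z_j$ is
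\begin{equation}\label{tj}
t_j=u+\frac{x_k+O(s_ju^2)}{u},\qquad s_ju^2\ll1,
\end{equation}
uniformly on the region.

\subsubsection*{Step 3: The pointwise limit}

Fix $x$. For bounded $w$ we have $n(1-\Phi(u+w/u))\sim e^{-w}$ uniformly. Since $\sum_js_ju^2\ll\log n=o(n)$, it follows from \eqref{tj} that
\[
\sum_{j>k}(1-\Phi(t_j))\to e^{-x_k}.
\]
The error in Lemma~\ref{lem:compare}(i) is $O(ne^{-u^2})=O(u^2/n)$. Therefore $Q_n(x)\to\exp(-e^{-x_k})$.

\subsubsection*{Step 4: Domination and conclusion}

By \eqref{tj}, $t_j\le u-w/u$ with $w=-x_k-C$. On our region, $w\le(k+2)u^2$. The normal hazard rate at $t$ is at least $t$, so for $w\ge0$,
\[
n(1-\Phi(u-w/u))\ge e^{\min(w,u^2)/2}\ge e^{w/(2k+4)}.
\]
Lemma~\ref{lem:compare}(ii) gives $Q_n(x)\le\exp(-ce^{w/(2k+4)})$ when $w\ge0$. Thus dominated convergence applies in \eqref{integral}. Since
\[
\int_{x_1>\dots>x_k}e^{-\sum x_i}\exp(-e^{-x_k})\,dx=1,
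\]
we obtain \eqref{lead}.

For the second assertion, Step 3 without conditioning gives
\[
\PP\Bigl(\max_{a\in A}Z_a\le u+t/u\Bigr)\to\exp(-e^{-t}).
\]
Apply Theorem~\ref{thm:GA} to the coordinate forms, with the parameters in Step 1 of Section~\ref{pf:GArace}. The number $s$, the normalized means and the variable $\zeta\varphi^{-1/2}$ introduced there are all $o_{\PP}(1/u)$. The limit therefore transfers to $(\varphi L)^{-1/2}\max_{a\in A}X_a$. \qed

\section{Proof of Theorem~\ref{thm:order}}\label{pf:order}

Let $W_A$ be the matrix with entries $W(a/a')$ for distinct $a,a'\in A$ and with zero diagonal. Harper and Lamzouri (2018) controlled these entries on average up to a power of $\log n$. We need the following sharp bound, which is proved in Section~\ref{pf:lemmas}.

\begin{lemma}\label{lem:norm}
If $2\le n=|A|\le q^{1/100}$, then
\[
\|W_A\|\ll\kappa_q(n)+\log\log3n\ll\log n.
\]
If also $n\to\infty$ and $n\le\exp((\log q)^{1/3})$, then
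\[
\|W_A\|\le(2+o(1))\log\log n+O(\kappa_q(n)).
\]
\end{lemma}

\subsubsection*{Step 1: Concentration of the order statistics}

Let $Y$ be the decreasing rearrangement of $n$ independent standard normal variables. Then $z=\EE Y$. Put $D=|Y-z|$. Let $Y'$ be an independent copy of $Y$, and let $F_n,F_n'$ be the two empirical distribution functions. The inequality $(a-b)^2\le4|\int_a^b|x|\,dx|$ gives
\[
\EE D^2=\tfrac12\EE|Y-Y'|^2\le2n\int|x|\,\EE|F_n(x)-F_n'(x)|\,dx\ll n^{1/2}.
\]
In particular, $|z|^2=n-\EE D^2=n-O(n^{1/2})$. Sorting is $1$-Lipschitz in the Euclidean norm, so Gaussian concentration applies to $D$. Using $D^2\le2(\EE D)^2+2(D-\EE D)^2$, we obtain
\begin{equation}\label{mgf}
\log\EE e^{\lambda D^2}\ll\lambda n^{1/2}\qquad(0\le\lambda\le1/16).
\end{equation}

\subsubsection*{Step 2: Expanding the Gaussian density}

Write the restriction of $R$ to $A=\{a_1,\dots,a_n\}$ as $I+J$. By \eqref{RW} and Lemma~\ref{lem:norm}, $\|J\|\le\epsilon:=C\eps_q(n)$. Since $\kappa_q(n)\le\log(n+1)$, we can choose $c_0$ so that $\epsilon\le1/32$.

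Put $M=I-(I+J)^{-1}$. Then $\|M-J\|\le2\epsilon^2$ and $\|M\|\le2\epsilon$. Also $\log\det(I+J)=O(\epsilon^2n)$, because $J$ has trace zero. Comparison with the standard normal density gives
\[
n!\,P_A(a_1,\dots,a_n)=\det(I+J)^{-1/2}\,\EE\exp(\tfrac12Y^{\mathsf T}MY).
\]
For $0<\theta\le1$,
\[
\tfrac12|Y^{\mathsf T}MY-z^{\mathsf T}Mz|\le\epsilon(2|z|D+D^2)\le\epsilon\theta n+2\epsilon D^2/\theta.
\]
Take $\theta=\max(n^{-1/4},32\epsilon)$. Using \eqref{mgf} for the upper bound and Jensen's inequality for the lower bound, we find
\[
\log(n!\,P_A)=\tfrac12z^{\mathsf T}Jz+O(\epsilon n^{3/4}+\epsilon^2n).
\]

\subsubsection*{Step 3: Conclusion}

The last display shows that $P_A\ge\exp(-O(n\log n))$. Hence Theorem~\ref{thm:GArace} gives $\log\delta=\log P_A+O(q^{-1/20})$. By \eqref{RW},
\[
z^{\mathsf T}Jz=-z^{\mathsf T}W_Az/L+O(n^2/\varphi).
\]
Both new errors are $O(\eps_q(n))$. The bound on the main term follows from Lemma~\ref{lem:norm} and $|z|^2\le n$. \qed

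\section{Proof of Theorem~\ref{thm:threshold}}\label{pf:threshold}

The upper bounds in (i) and (ii) follow from Theorem~\ref{thm:order} and Lemma~\ref{lem:norm}. For (ii), note that $\kappa_q(n)=n\log q/q=o(1)$. It remains to construct biased rankings. We use the standard facts
\[
z_{n+1-i}=-z_i,\qquad z_1\le(2\log n)^{1/2},\qquad z_{\lfloor n/4\rfloor}\to\Phi^{-1}(3/4)>1/2.
\]

\subsubsection*{Step 1: Separating clusters}

Let $B_1,\dots,B_t\subset G$ have total size $n\le q^{1/100}$. Multiply them by independent uniform elements of $G$. The expected number of coincidences is at most $n^2/\varphi$. The expected sum of $W(a/a')$ over pairs in different translates is $O(n^2\log q/\varphi)$. So some choice makes the translates disjoint and this sum at most $q^{-1/2}$.

Translation preserves $W(a/a')$ within a cluster. We may therefore assemble $A$ from prescribed clusters, some of them singletons, with cross terms contributing $o(1)$ to $z^{\mathsf T}W_Az$.

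\subsubsection*{Step 2: The lower bound in (i)}

Let $n'=\lfloor n/4\rfloor$. Call $\sum_{a\ne a'\in B}W(a/a')$ the weight of a cluster $B$. We give two collections of clusters, each of total size at most $n'$.

First let $d$ attain the maximum in \eqref{kappa}. We have $|K_d|\le d$, and $K_e\subset K_d$ for $e\mid d$. Also $|K_e|\ge2$ for every prime power $e\mid q$ other than $2$. Hence $K_d$ has weight at least
\[
|K_d|\sum_{e\mid d}\Lambda(e)(1-1/|K_e|)\ge\tfrac12|K_d|\log(d/2).
\]
If $|K_d|\le n'$, take $\lfloor n'/|K_d|\rfloor$ copies of $K_d$. Otherwise take an $n'$-element subset of $K_d$ with at least the average weight. In either case the total weight is at least $cn(\kappa_q(n)-1)$.

Next let $y=(\log n)/3$, so that $\prod_{p\le y}p\le4^y\le n^{1/2}$. Let $B$ consist of the squarefree products of the primes $p\le y$ with $p\nmid q$. These are distinct modulo $q$. Each has one neighbor in $B$ with ratio $p^{\pm1}$ for every such $p$. Taking $\lfloor n'/|B|\rfloor$ copies gives total weight at least
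\[
cn\sum_{p\le y,\,p\nmid q}\frac{\log p}p\ge cn\bigl(\log\log n-\kappa_q(n)-O(1)\bigr).
\]
Here we used Mertens' estimate, and the fact that the product of the omitted primes is a divisor of $q$ not exceeding $n$.

For $n\ge n_0$, one of the two collections has weight $\gg n(\kappa_q(n)+\log\log3n)$. Give its members the highest ranks, where $z_i\ge1/2$, and fill the other ranks with singletons. Since $W\ge0$, Step 1 gives $z^{\mathsf T}W_Az/L\gg n\eps_q(n)$. If $n_0$ is large and $c_1$ is small, this dominates the error in Theorem~\ref{thm:order}. Part (i) follows.

\subsubsection*{Step 3: The lower bounds in (ii)}

We use a box of smooth numbers, a device going back to G\'al (1949). Let $\ell=2\lceil\log\log n\rceil$ and
\[
B=\Bigl\{\prod_{p\le\log n}p^{e_p}:0\le e_p<\ell\Bigr\}.
\]
Then $|B|=n^{o(1)}$, and every member of $B$ is at most $q^{o(1)}$. For $a,a'\in B$ and $m\le q^{1/2}$, the congruence $a\equiv ma'\bmod q$ forces $a=ma'$. Also $a\not\equiv-a'$.

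Let $\sigma_+(a)=1$ and $\sigma_-(a)=(-1)^{\sum e_p}$. In \eqref{Wprime}, the higher prime powers contribute $O(1)$ to each row sum. Therefore
\begin{align}
\sum_{a\ne a'\in B}W(a/a')\sigma_\pm(a)\sigma_\pm(a')
&=\pm2\Bigl(1-\frac1\ell\Bigr)|B|\sum_{p\le\log n}\frac{\log p}p+O(|B|)\notag\\
&=\pm(2+o(1))|B|\log\log n.\label{box}
\end{align}

Form $A$ from $\lfloor n/|B|\rfloor$ copies of $B$ and the necessary singletons. For the plus sign, give each copy a block of $|B|$ consecutive ranks. For the minus sign, note that $\sigma_-$ takes each value on half of $B$. Give the positive half of each copy a block of $|B|/2$ consecutive ranks from the top half, and give its negative half the mirror image of that block.

Replace $z$ on each block by one of its values there, using opposite values on mirrored blocks in the minus case. Replace it by zero on the singletons. Call the result $\bar z$. By monotonicity, $|z-\bar z|^2\ll|B|\log n=n^{o(1)}$. On each copy, $\bar z$ is a multiple of $\sigma_\pm$. Thus \eqref{box}, Step 1 and Lemma~\ref{lem:norm} give
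\[
z^{\mathsf T}W_Az=\bar z^{\mathsf T}W_A\bar z+n^{1/2+o(1)}=\pm(2+o(1))n\log\log n.
\]
Theorem~\ref{thm:order} now proves (ii).

\subsubsection*{Step 4: Proof of (iii)}

Adding a contestant splits a ranking into $n+1$ rankings. So $n!\,\delta$ is an average of $n+1$ values of $(n+1)!\,\delta$, and $\Delta^\pm(q,n)$ are nondecreasing in $n$.

We argue along subsequences. If $n<n_0$, both conditions in (iii) hold, by Theorem~\ref{thm:order}. If $n_0\le n\le q^{c_1}$, they are equivalent by (i). If $n>q^{c_1}$, both fail, by (i) and monotonicity. \qed

\section{Proof of Theorem~\ref{thm:GA}}\label{pf:GA}

Define
\[
\psi(x)=\Bigl(1+\sum_{f\in\mathcal F}e^{\beta(f(x)-t-s/2)}\Bigr)^{-1}.
\]
Then
\begin{equation}\label{sandwich}
(1+\eta)^{-1}1_{\{h(x)\le t\}}\le\psi(x)\le1_{\{h(x)\le t+s\}}+\eta.
\end{equation}
Fix $x,y\in\mathbb R^n$, and put $\theta=2\beta\|y\|_\infty$ and $D(\lambda)=1/\psi(x+\lambda y)$. For every $j\ge1$ we have $|D^{(j)}|\le\theta^jD$. It follows that, for $0\le\lambda\le1$,
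\[
e^{-\theta}\le\frac{\psi(x+\lambda y)}{\psi(x)}\le e^\theta,\qquad
\Bigl|\frac{d^4}{d\lambda^4}\psi(x+\lambda y)\Bigr|\le C\theta^4e^\theta\psi(x).
\]

Take $y$ to be $y_l=\Rea(v_lU_l)$ or $y_l^*=\Rea(v_lg_l)$. These vectors are symmetric and have the same covariance. The corresponding $\theta$ is at most $2\beta\|v_l\|_\infty$ or $2\beta\|v_l\|_\infty|g_l|$. Since $\beta\|v_l\|_\infty\le1$, Taylor's theorem gives
\[
|\EE\psi(x+y_l)-\EE\psi(x+y_l^*)|\le C\beta^4\|v_l\|_\infty^4\psi(x).
\]
Both expectations are at least $c\psi(x)$. Each is therefore at most $\exp(C\beta^4\|v_l\|_\infty^4)$ times the other.

Replace the summands of $S$ one at a time, integrating this inequality against the law of the remaining sum. The hybrid sums converge to $S^*$ in $L^2$, and $\psi$ is bounded and continuous. Hence
\[
|\log\EE\psi(S)-\log\EE\psi(S^*)|\le C\beta^4\sum_l\|v_l\|_\infty^4.
\]
Together with \eqref{sandwich}, this proves both inequalities. \qed

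\section{Proof of Theorem~\ref{thm:GArace}}\label{pf:GArace}

\subsubsection*{Step 1: Choosing the parameters}

For each pair $(\chi,\gamma_\chi)$ in \eqref{model}, take the vector with coordinates
\[
v(a)=2\chi(a)\bigl(\varphi L(1/4+\gamma_\chi^2)\bigr)^{-1/2},\qquad a\in A.
\]
Then $(\varphi L)^{-1/2}X_a=S_a-(\varphi L)^{-1/2}c_q(a)$. By the divisor bound, the last term has absolute value at most $q^{-1/2+o(1)}$. If $\zeta$ is an independent standard normal variable, then $(S_a^*+\zeta\varphi^{-1/2})_{a\in A}$ has covariance \eqref{R}. We may thus take it to be the restriction of $Z$ to $A$.

Since $\varphi L\gg q$, we have $\|v\|_\infty\ll q^{-1/2}$. Moreover $\sum\|v\|_\infty^2\le2$, so $\sum\|v\|_\infty^4\ll1/q$. Choose $\beta=q^{1/5}$ and $s=q^{-1/10}$. For any class with $|\mathcal F|\le q$, the multiplicative factor in Theorem~\ref{thm:GA} is $1+O(q^{-1/5})$, and $\eta\le\exp(-q^{1/30})$.

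\subsubsection*{Step 2: Writing the ranking as a supremum}

Label $A$ with $a_1,\dots,a_k$ first. Let $\mathcal F$ consist of the forms $x_{i+1}-x_i$ for $i<k$ and $x_j-x_k$ for $j>k$. The ranking is the event $h<0$. The function $h$ is unchanged by adding a constant vector, so $h(S^*)=h(Z)$. The bound on the means gives
\[
\PP(h(S)\le-s)\le\delta_A\le\PP(h(S)\le s).
\]
Theorem~\ref{thm:GA} therefore bounds $\delta_A$ between $\PP(h(Z)\le-2s)$ and $\PP(h(Z)\le2s)$, up to the errors allowed in the statement.

\subsubsection*{Step 3: Removing the gaps}

Let $y=2s(k,k-1,\dots,1,0,\dots,0)$. Then $h(x+y)=h(x)-2s$. Let $R_A$ be the restriction of $R$ to $A$. By Lemma~\ref{lem:cov},
\[
\sigma:=(y^{\mathsf T}R_A^{-1}y)^{1/2}\ll sk^{3/2}(\log q)^{1/2}.
\]
The likelihood ratio of $Z+y$ to $Z$ is $e^{\sigma\xi-\sigma^2/2}$, where $\xi=y^{\mathsf T}R_A^{-1}Z/\sigma$ is standard normal. Splitting at $\xi=T$ gives, for every Borel set $K$,
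\[
\PP(Z+y\in K)\le e^{\sigma T}\PP(Z\in K)+1-\Phi(T-\sigma).
\]
Take $T=q^{1/50}$. Then $\sigma T\ll q^{-1/20}$ and $1-\Phi(T-\sigma)\le\exp(-q^{1/30})$. Applying the inequality with $K=\{h\le0\}$ and with $K=\{h\le-2s\}$ proves the theorem. \qed

\section{Proofs of Lemmas~\ref{lem:cov} and~\ref{lem:norm}}\label{pf:lemmas}

Write $\hat\mu(\chi)=\sum_r\mu(r)\chi(r)$. Let $\chi^*$ be the primitive character inducing $\chi$, and let $q^*$ be its conductor. For $p^\alpha\,\|\,q$ and $1\le i\le\alpha$, the size of $K_{p^i}$ is $\varphi(q)/\varphi(q/p^i)\in[p^i/2,p^i]$. Summing these values gives
\begin{equation}\label{geom}
\sum_{i=j}^\alpha\frac1{|K_{p^i}|}=\frac1{\varphi(p^j)}\qquad(1\le j\le\alpha).
\end{equation}
An element $r\ne1$ lies in $K_{p^\alpha}$ for at most one prime $p\mid q$.

\subsection{Proof of Lemma~\ref{lem:cov}}

We use three classical facts about nonprincipal characters (Montgomery and Vaughan, 2007, Chapters 10, 13 and 14). First, the Riemann--von Mangoldt formula provides a zero of bounded height, so $V(\chi)\gg1$. Second, under GRH,
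\[
V(\chi)=\log(q^*/\pi)-\gamma_0-(1+\chi(-1))\log2+2\Rea\frac{L'}{L}(1,\chi^*),
\]
where $\gamma_0$ is Euler's constant. Third, GRH gives $\sum_{m\le x}\Lambda(m)\chi^*(m)\ll x^{1/2}\log^2(qx)$. By partial summation, for $y\ge2$,
\begin{equation}\label{tail}
\frac{L'}{L}(1,\chi^*)=-\sum_{m\le y}\frac{\Lambda(m)\chi^*(m)}m+O(y^{-1/2}\log^2(qy)).
\end{equation}

Orthogonality gives $\hat\mu_d(\chi)=1_{\{d\mid q/q^*\}}$ and $\hat\nu_m(\chi)=\chi^*(m)$. In particular, $\hat W_1(\chi)=\log(q/q^*)$. Taking $y=q^3$, we obtain, for $\chi\ne\chi_0$,
\[
V(\chi)=\log(q/2\pi)-\gamma_0-\hat W(\chi)+O(q^{-3/2}\log^2q).
\]
The total mass of $W$ is $7\log q+O(1)$. Thus $L\ll\log q$, and the last formula holds for $\chi_0$ with error $O(\log q)$. Fourier inversion gives
\[
\frac1\varphi\sum_\chi V(\chi)\chi(r)=(\log(q/2\pi)-\gamma_0)1_{\{r=1\}}-W(r)+O\Bigl(\frac{\log q}\varphi\Bigr).
\]

By \eqref{geom}, $W_1(r)\le1$ for $r\ne1$, and $W_1(1)=\sum_{p\mid q}\log p/(p-1)\ll\log\log q$. In $W_3(r)$, the powers of primes dividing $q$ contribute at most $2\sum_p\log p/(p-1)^2$. Among the other $m$ in a given class, the least one contributes $O(1)$ and the rest contribute $O(\log^2q/q)$. So $W_3(r)\ll1$ for all $r$. The same estimates give \eqref{Wprime} when $q$ is prime.

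The case $r=1$ of the inversion formula now gives the estimate for $L$, and the case $r\ne1$ gives \eqref{RW}. Finally, the eigenvalues of $R$ are $V(\chi)/L$. \qed

\subsection{Proof of Lemma~\ref{lem:norm}}

Let $f$ be a real unit vector on $G$ supported in $A$. The contribution of $W_2$ to its quadratic form is $O(1)$. We treat $W_3$ and $W_1$ separately.

\subsubsection*{Step 1: The prime power terms}

Put $\omega(\chi)=|\hat f(\chi)|^2/\varphi$. This is a probability on the characters, and $\omega(\chi)\le n/\varphi$. For any $\mu$ with $\mu(r)=\mu(r^{-1})$,
\[
\sum_{a,a'}\mu(a/a')f(a)f(a')=\sum_\chi\omega(\chi)\hat\mu(\chi).
\]
Including the diagonal of $W_3$ changes the form by $O(1)$.

Suppose first that $n>\exp((\log q)^{1/3})$. Applying \eqref{tail} at $y=(\log q)^4$ and at $y=q^3$ gives $\hat W_3(\chi)\ll\log\log q\ll\log\log n$ for $\chi\ne\chi_0$. The principal character contributes $O(n\log q/\varphi)$. This is the required bound.

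Suppose now that $n\le\exp((\log q)^{1/3})$. The terms with $m>n^2$ contribute to each entry at most a constant multiple of
\[
\frac{\log n}{n^2}+\frac{\log^2q}q+\sum_p\frac{\log p}{p\max(p,n^2)}\ll\frac1n.
\]
They therefore have norm $O(1)$ on $A$. The higher prime powers have total mass $O(1)$. Put $j=\lceil\log n\rceil+2$ and $y=j\log j$. The primes $p\le y$ have mass $2\log y+O(1)$.

It remains to bound $\sum_\chi\omega(\chi)|T(\chi)|$, where
\[
T(\chi)=\sum_{y<p\le n^2}\frac{\chi^*(p)\log p}p.
\]
Expand $|T|^{2j}$, and let $m,m'$ be two products of $j$ primes arising in the expansion. If $q'$ is the largest divisor of $q$ coprime to $mm'$, then
\[
\frac1\varphi\sum_\chi\chi^*(m)\overline{\chi^*(m')}=\frac{\varphi(q')}\varphi1_{\{m\equiv m'\bmod q'\}}.
\]
When $m\ne m'$, the congruence forces $q'\le n^{2j}=q^{o(1)}$. Consequently,
\[
\frac1\varphi\sum_\chi|T(\chi)|^{2j}\le j!\Bigl(\sum_{p>y}\frac{\log^2p}{p^2}\Bigr)^j+q^{-1+o(1)}(C\log n)^{2j}\le C^j.
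\]
H\"older's inequality gives $\sum_\chi\omega(\chi)|T(\chi)|\ll n^{1/(2j)}\ll1$. So $W_3$ contributes at most $2\log y+O(1)$ in absolute value. This is $O(\log\log3n)$, and it is $(2+o(1))\log\log n$ as $n\to\infty$.

\subsubsection*{Step 2: An entropy bound for the divisor terms}

We show that the off-diagonal part of $W_1$ has norm $O(\log n)$ on $A$. Its entries are nonnegative, so we may take $f\ge0$ and restore diagonal terms when convenient. By \eqref{geom}, the primes $p>n^2$ give off-diagonal entries $O(\log n/n^2)$, and hence norm $O(1)$.

For the other primes we use the chain rule for entropy, as in edge-isoperimetric inequalities on product spaces. Let $\xi$ be a random element of $G$ with law $f^2$, and let $(\xi_p)_{p\mid q}$ be its Chinese remainder coordinates. Within each coset of $K_{p^\alpha}$, rank the points by decreasing $f$, and call the rank $\rho_p(a)$. Given its coset, a point of rank $\rho$ has probability at most $1/\rho$. With $H$ denoting Shannon entropy, we get
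\begin{equation}\label{entropy}
\sum_{p\mid q}\EE\log\rho_p(\xi)\le\sum_{p\mid q}H(\xi_p\mid\xi_{p'},\,p'\ne p)\le H(\xi)\le\log n.
\end{equation}

Fix $i\le\alpha$ and put $N=|K_{p^i}|$. Set $g(1)=1/N$, and $g(\rho)=\min(1,(\rho/N)^{1/2})$ for $\rho\ge2$. The points of a coset of $K_{p^i}$ have distinct ranks, so the sum of $1/g(\rho_p(a))$ over that coset is at most $3N$. Cauchy--Schwarz on each coset yields
\[
\sum_{a,a'}\mu_{p^i}(a/a')f(a)f(a')\le3\,\EE g(\rho_p(\xi)).
\]
For $\rho\ge2$ we have, uniformly in $p$,
\[
\sum_{i\ge1}(\log p)\min\bigl(1,(2\rho/p^i)^{1/2}\bigr)\ll\log\rho.
\]
Indeed, if $p\le2\rho$, the terms with $p^i\le2\rho$ sum to at most $\log2\rho$ and the rest form a geometric series of size $O(\log p)$. If $p>2\rho$, the sum is $O((\rho/p)^{1/2}\log p)=O(\log\rho)$.

Together with \eqref{geom}, this bounds the contribution of the powers of $p$ by
\[
\frac{3\log p}{p-1}+C\,\EE\log\rho_p(\xi).
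\]
Summing over $p\mid q$ with $p\le n^2$, and using \eqref{entropy}, gives $O(\log n)$.

\subsubsection*{Step 3: Replacing $\log n$ by $\kappa_q(n)$}

Define the divisor $D$ of $q$ by $\log D=\sum_{d\mid q,\,d\le n}\Lambda(d)$. Suppose that $D>n$. All prime factors of $D$ are at most $n$. Either one of them exceeds $n^{1/2}$, or we can multiply them successively until the product first exceeds $n^{1/2}$. In both cases $q$ has a divisor in $(n^{1/2},n]$. Thus $\kappa_q(n)\ge\frac12\log n$, and Step 2 suffices.

Suppose that $D\le n$. The terms of $W_1$ with $d\le n$ have total mass $\log D\le\kappa_q(n)$. A nonzero off-diagonal entry from the terms with $d>n$ involves a single prime $p$. By \eqref{geom}, it is at most $2\log d/d$, where $d\mid q$ is the least power of $p$ exceeding $n$. Every such entry is at most $2\kappa_q(n)/n$, so these terms have norm at most $2\kappa_q(n)$ on $A$.

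Thus $W_1$ contributes $O(\kappa_q(n))$ in all cases. Combining this with Step 1 proves the lemma. \qed

\appendix
\section{A brief comparison of moduli}

By Theorem~\ref{thm:threshold}(iii), fairness always requires $n=o(\log q)$. In that range, \eqref{kappa} gives the following criteria.
\begin{center}
\begin{tabular}{ll}
Modulus & \eqref{fair} holds if and only if\\\hline
$q$ prime & $n=o(\log q/\log\log\log q)$\\
$q$ a power of $2$, or a primorial & $n=o(\log q/\log\log q)$
\end{tabular}
\end{center}
The first line uses $\kappa_q(n)=o(1)$, and the second uses $\kappa_q(n)\asymp\log n$. Since $0\le\kappa_q(n)\le\log(n+1)$, the threshold for every modulus lies between these two orders.

For the race among all classes modulo a prime $q$, Theorem~\ref{thm:lead} and \eqref{Wprime} give the following limits, uniformly in $a$.
\begin{center}
\begin{tabular}{c|ccccc}
$r$ & $-1$ & $2$ & $3$ & $4$ & $6$\\\hline
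$\lim\varphi^2\,\delta_G(a,ra)$ & $1/4$ & $1/2$ & $3^{-2/3}$ & $2^{-1/2}$ & $1$
\end{tabular}
\end{center}

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Chatterjee, S. (2005). A simple invariance theorem. arXiv:math/0508213.
\item Chen, W.-K., Dafnis, N. and Paouris, G. (2015). Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 643--689.
\item Chernozhukov, V., Chetverikov, D. and Kato, K. (2014). Gaussian approximation of suprema of empirical processes. \emph{Ann. Statist.} 42, 1564--1597.
\item Feuerverger, A. and Martin, G. (2000). Biases in the Shanks--R\'enyi prime number race. \emph{Experiment. Math.} 9, 535--570.
\item Fiorilli, D. and Martin, G. (2013). Inequities in the Shanks--R\'enyi prime number race: an asymptotic formula for the densities. \emph{J. Reine Angew. Math.} 676, 121--212.
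\item Ford, K., Harper, A. J. and Lamzouri, Y. (2019). Extreme biases in prime number races with many contestants. \emph{Math. Ann.} 374, 517--551.
\item G\'al, I. S. (1949). A theorem concerning Diophantine approximations. \emph{Nieuw Arch. Wiskunde} (2) 23, 13--38.
\item Harper, A. J. and Lamzouri, Y. (2018). Orderings of weakly correlated random variables, and prime number races with many contestants. \emph{Probab. Theory Related Fields} 170, 961--1010.
\item Lamzouri, Y. (2012). The Shanks--R\'enyi prime number race with many contestants. \emph{Math. Res. Lett.} 19, 649--666.
\item Lamzouri, Y. (2013). Prime number races with three or more competitors. \emph{Math. Ann.} 356, 1117--1162.
\item Leadbetter, M. R., Lindgren, G. and Rootz\'en, H. (1983). \emph{Extremes and Related Properties of Random Sequences and Processes}. Springer.
\item Montgomery, H. L. and Vaughan, R. C. (2007). \emph{Multiplicative Number Theory I: Classical Theory}. Cambridge University Press.
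\item Qiu, J. (2025). Asymptotics of higher criticism via Gaussian approximation. arXiv:2511.06789.
\item Rubinstein, M. and Sarnak, P. (1994). Chebyshev's bias. \emph{Experiment. Math.} 3, 173--197.
\item Sen, A. and Vir\'ag, B. (2013). The top eigenvalue of the random Toeplitz matrix and the sine kernel. \emph{Ann. Probab.} 41, 4050--4079.
\end{list}

\end{document}
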